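\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\II}{I\!\!I}
\newcommand{\f}{\mathbf{f}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title[Isometric Embedding of Complete Surfaces]
{Isometric Embedding without Self-Intersections of Complete Surfaces with Negative Gauss Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

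\begin{abstract}
Yau asked for a condition, such as a rate of decay of the curvature, under which a complete negatively curved surface can be isometrically embedded in $\R^3$. The known existence theorems produce immersions, which may cross themselves. We prove that a complete simply connected surface with negative Gauss curvature and finite total curvature has a smooth isometric \emph{embedding} in $\R^3$, under restrictions on the oscillation of the curvature that are no stronger than those used for immersions. The surface is rolled up into two disjoint scrolls with skew axes. Weighted Riemann invariants of the Gauss-Codazzi system and a comparison principle control the radius of each layer with an error smaller than its distance to the next layer.
\end{abstract}

\maketitle

\section{Introduction}

An isometric immersion of a Riemannian manifold $(\mathcal M,\mathfrak g)$ in a Euclidean space is a map $\f$ with
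\begin{equation}\label{iso}
d\f\cdot d\f=\mathfrak g .
\end{equation}
It is an \emph{embedding} if it is also a homeomorphism onto its image, and only then is $\mathcal M$ realized as a submanifold. In high codimension, or in the class $C^1$, the methods of Nash \cite{N1,N2} and Kuiper \cite{Ku} leave enough freedom to avoid self-intersections. For smooth surfaces in $\R^3$ the system \eqref{iso} is determined and transversal self-intersections are stable, so that embedding is a separate problem from immersion. For complete surfaces of positive curvature, convexity removes the difference. Nothing of the kind is available for negative curvature. A general reference is Han-Hong \cite{HH}.

Let $\mathcal M$ be a complete simply connected surface with Gauss curvature $K=-k^2$, $k>0$. By Hilbert \cite{Hi} and Efimov \cite{E1,E2}, there is no smooth isometric immersion in $\R^3$ if $k$ is bounded away from zero, or if $k$ and $|\nabla(1/k)|$ are bounded. On the other hand, Poznyak \cite{P} showed that every bounded part of $\mathcal M$ can be immersed. Problem 57 in Yau's list \cite{Y} asks for a nontrivial sufficient condition for a complete negatively curved surface to embed isometrically in $\R^3$, and suggests a rate of decay of the curvature; see also \cite{H2}.

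The corresponding question for immersions has been answered in three steps. Let $(\theta,\rho)$ be geodesic polar coordinates. Under bounds on the angular derivatives of $\ln k$, Hong \cite{H} obtained a smooth isometric immersion when $k\rho^{1+\delta}$ is decreasing for large $\rho$. Cao-Huang-Wang \cite{CHW} treated the case where $k\rho^{1+\delta}$ is increasing, $\rho k\to0$, and $k$ is integrable along rays. The most recent result is the following.

\begin{theorem*}[{\bf Cao-Han-Huang-Wang \cite{CHHW}}]
Suppose that $\int_{\mathcal M}|K|\,dA<\infty$ and that $\rho^{2+2\delta}|K|=\overline K(\rho)a^2(\theta,\rho)$ for large $\rho$. Here $\delta\in(0,1/2)$, $\overline K$ is monotone, the functions $a$, $a^{-1}$, $\partial_\theta^i\ln a$, $\rho\partial_\theta^i\partial_\rho\ln a$ $(i=1,2,3)$ are bounded, and $\int^\infty\max_\theta|\partial_\rho a|\,d\rho<\infty$. Then $(\mathcal M,\mathfrak g)$ has a smooth isometric immersion in $\R^3$.
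\end{theorem*}

For immersions of lower regularity we refer to \cite{CSW,Li} and the references there.

\begin{remark}
None of the three theorems asserts injectivity, and their proofs wind the surface very tightly. In \cite{CHW}, for instance, the initial data are constant on an arc of the base geodesic. For small amplitude this arc is wrapped many times around one circle. To our knowledge, no rate of decay in $\rho$ has been shown to yield an embedding, even for rotationally symmetric metrics.
\end{remark}

We solve the embedding problem for a class of surfaces containing those of all three theorems.

\begin{theorem}[{\bf Main Theorem}]\label{main}
Let $(\mathcal M,\mathfrak g)$ be a smooth complete simply connected surface with Gauss curvature $K=-k^2$, $k>0$, and write $\mathfrak g=G^2d\theta^2+d\rho^2$ in geodesic polar coordinates. Assume:
\begin{itemize}
\item[(A1)] $\int_{\mathcal M}|K|\,dA<\infty$;
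\item[(A2)] $\partial_\theta\ln k$, $\partial_\theta^2\ln k$ and $\rho\,\partial_\theta\partial_\rho\ln k$ are bounded;
\item[(A3)] there are $\delta\in(0,1/2)$ and a continuous integrable function $\psi_0\geq0$ on $[0,\infty)$ such that one of the two inequalities
\[
\text{\rm(S)}\quad \partial_\rho\ln(k\rho^{1+\delta})\geq-\psi_0(\rho),
\qquad
\text{\rm(F)}\quad \partial_\rho\ln(k\rho^{1+\delta})\leq\psi_0(\rho)
\]
holds everywhere outside a compact set.
\end{itemize}
Then $(\mathcal M,\mathfrak g)$ has a smooth isometric embedding in $\R^3$.
\end{theorem}

\begin{remark}
The letters (S) and (F) stand for slow and fast decay. The hypotheses of \cite{H} imply (A1), (A2) and (F), and those of \cite{CHW} imply (A1), (A2) and (S), in both cases with $\psi_0=0$. Those of \cite{CHHW} imply (A1)--(A3) with $\psi_0=\max_\theta|\partial_\rho\ln a|$ for large $\rho$.
\end{remark}

\begin{remark}
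The theorem applies when $K=-\rho^{-2}(\ln\rho)^{-p}$ for large $\rho$, for any $p>1$. For $p=0$ there is not even an immersion \cite{E2}. It also applies to the metric of Enneper's surface, for which $k$ is of order $\rho^{-4/3}$.
\end{remark}

\begin{remark}
The embedding we construct is not proper: its image is a submanifold of $\R^3$, but not a closed subset. We make no claim about proper embeddings.
\end{remark}

As a consequence, Poznyak's theorem also holds with embeddings.

\begin{corollary}\label{cor}
Every bounded open subset of a smooth complete simply connected surface with $K<0$ has a smooth isometric embedding in $\R^3$.
\end{corollary}

Our starting point is the idea of Cao-Huang-Wang \cite{CHW}. They divide the Riemann invariants $w,z$ of the Gauss-Codazzi system by $k$, observe that the sum of the weighted invariants $r=w/k$, $s=z/k$ is damped while their difference remains of constant size, and build control functions for Hong's comparison principle on this fact. We use the geometric meaning of the difference. Up to a metric factor, $(r-s)/2$ is the radius with which the surface is rolled up. A plane curve with monotone radius of curvature is simple, by the Tait-Kneser theorem (see \cite{GTT}). Thus the layers of a roll stay apart if $r-s$ is known with an error smaller than its change over one turn.

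Two further ingredients are needed. First, our radius tends to zero on both sides of the surface, so it cannot be monotone, and there are two rolls. Both widen linearly at infinity, so their axes have to diverge. We join them along a strip on which the derivatives of $r$ and $s$ are not small, and describe this strip by a special solution of a limit system. Second, to reach the required accuracy when $k$ is not integrable along rays, we use control functions that are themselves approximate solutions of the nonlinear system.

Section \ref{special} constructs the special solution. Section \ref{global} continues it to a global solution of the Gauss-Codazzi system. Section \ref{embed} shows that the resulting surface is embedded.

\section{A Special Solution with Two Scrolls}\label{special}

Let $(x_1,x_2)=(x,t)$ be global coordinates on $\mathcal M$, with Christoffel symbols $\Gamma^i_{jl}$. For functions $w>z$, the quadratic form
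\begin{equation}\label{II}
\II=\frac{2k\sqrt{|\mathfrak g|}}{w-z}\,(dx-w\,dt)(dx-z\,dt)
\end{equation}
satisfies the Gauss equation. It satisfies the Codazzi equations if and only if
\begin{equation}\label{wz}
\begin{split}
w_t+zw_x&=\tfrac12(w-z)(\dt+w\dx)\ln k-\Gamma^1+w\Gamma^2,\\
z_t+wz_x&=\tfrac12(z-w)(\dt+z\dx)\ln k-\Gamma^1+z\Gamma^2,
\end{split}
\end{equation}
where $\Gamma^i=\Gamma^i_{22}+\Gamma^i_{12}(w+z)+\Gamma^i_{11}wz$. This is the system of Rozhdestvenski\u\i\ and Poznyak; see \cite{HH} or \cite[Section 2]{CHW}. By Bonnet's theorem, a global smooth solution with $w>z$ gives a smooth isometric immersion with second fundamental form \eqref{II}.

Put $k_*(\rho)=k(0,\rho)$. By (A2), (A1) and the inequality $G\geq\rho$,
\begin{equation}\label{kstar}
C^{-1}k_*(\rho)\leq k(\theta,\rho)\leq Ck_*(\rho),\qquad \int_0^\infty\rho k_*^2\,d\rho<\infty .
\end{equation}
For every $\gamma>0$ there is a complete geodesic $\ell$, with arclength parameter $y$, along which
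\begin{equation}\label{far}
\int_\R|y|k^2dy\leq\gamma,\qquad \int_0^\infty k^2dy=\int_{-\infty}^0k^2dy=:c_0 .
\end{equation}
Indeed, take $\ell$ at distance $d$ from the pole, and first measure $y$ from its nearest point. Since $(\rho^2/2)_{yy}\geq1$, we have $|y|\leq\rho|\rho_y|$. Hence $\int|y|k^2dy\leq C\int_d^\infty\rho k_*^2d\rho$, which is small for large $d$. Now move the origin of $y$ to the median of the measure $k^2dy$. This does not increase $\int|y|k^2dy$.

The number $\gamma$ will be fixed in Lemma \ref{model}. We use geodesic coordinates based on the geodesic orthogonal to $\ell$ at $y=0$. They are global, $\ell=\{x=0\}$, and
\begin{equation}\label{fermi}
\mathfrak g=B^2dx^2+dy^2,\qquad B_{yy}=k^2B,\quad B(x,0)=1,\quad B_y(x,0)=0 .
\end{equation}
In the rest of this section, $B$ and $k$ denote the restrictions to $\ell$, and $\br\xi=(1+\xi^2)^{1/2}$.

Take $t=y$ in \eqref{wz} and substitute $x=\eps\xi$, $w-z=2\eps kV$, $w+z=2\eps B^{-2}W$. The formal limit as $\eps\to0$ is
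\begin{equation}\label{limit}
W_y+B^{-2}WW_\xi=B^2k^2VV_\xi,\qquad V_y+B^{-2}(WV_\xi-VW_\xi)=0 .
\end{equation}
In this limit a curve $y=\text{const}$, rescaled by the factor $(\eps B)^{-1}$, becomes a plane curve with arclength $\xi$ and radius of curvature $V$. We look for a solution for which all these curves are simple.

We begin with their shapes, described by the radius of curvature as a function of the turning angle $\vt$. For a function $g$ write $g_\pm(\vt)=g(\vt\mp\pi/2)$. Let $\Theta(\vt)=\cos\vt$ for $|\vt|\leq\pi/2$ and $\Theta=0$ elsewhere, so that
\[
(1+\partial_\vt^2)(\Theta*g)=g_++g_- .
\]
Let $\zeta\geq0$ be a smooth even function with integral one and small support. Let $p>0$ be smooth and even, constant on $[0,4]$, with $p'<0$ on $(4,\infty)$ and $p=\vt^{-1/2}$ for large $\vt$. For $\nu>0$ set
\begin{equation}\label{profiles}
\begin{split}
R^0&=\Theta*(\zeta+\nu p),\\
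R^\pm&=(1+\partial_\vt^2)R^0\pm(\zeta_+-\zeta_-)=2\zeta_\pm+\nu(p_++p_-).
\end{split}
\end{equation}
The curve of $R^0$ is nearly a semicircle with a small spiral at each end. The curves of $R^\pm$ are nearly segments with a small spiral at each end.

\begin{lemma}\label{shape}
If $\nu$ and the support of $\zeta$ are small, there is $c>0$ such that each function $R=(1-\lambda)R^0+\lambda R^\pm$, $0\leq\lambda\leq1$, satisfies
\begin{equation}\label{sep}
\Big|\int_{\vt_1}^{\vt_2}R\,e^{i\vt}d\vt\Big|\geq c\int_{\vt_1}^{\vt_2}\br\vt^{-3/2}d\vt
\qquad\text{whenever }\vt_2-\vt_1\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
By the reflection $\vt\mapsto-\vt$ it suffices to treat $R^+$. Write $R=R^\flat+\nu q$, with
\[
R^\flat=(1-\lambda)\Theta*\zeta+2\lambda\zeta_+,\qquad q=(1-\lambda)\Theta*p+\lambda(p_++p_-).
\]
The function $q$ is even, $q\geq c\br\vt^{-1/2}$, $q'\leq0$ on $[-3\pi/4,\infty)$, and $-q'\geq c\br\vt^{-3/2}$ on $[5/2,\infty)$. We use the identity
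\begin{equation}\label{TK}
\int_{\vt_1}^{\vt_2}q\sin(\vt-\vt_1)\,d\vt
=q(\vt_2)\big(1-\cos(\vt_2-\vt_1)\big)-\int_{\vt_1}^{\vt_2}q'\,\big(1-\cos(\vt-\vt_1)\big)d\vt .
\end{equation}
If $\vt_1\geq-3\pi/4$, both terms on the right are nonnegative, and their sum is at least $c\int_{\vt_1}^{\vt_2}\br\vt^{-3/2}d\vt$. For $1\leq\vt_2-\vt_1\leq6$ this comes from the first term. For $\vt_2-\vt_1\geq6$ it comes from the part of the second term over $[\vt_1+5,\vt_2]$. By symmetry, $\int_{\vt_1}^{\vt_2}q\sin(\vt_2-\vt)d\vt$ has the same lower bound if $\vt_2\leq3\pi/4$. We distinguish three cases.

If $\vt_1\geq0$, then $R^\flat\sin(\vt-\vt_1)\geq0$ on $[\vt_1,\vt_2]$, and \eqref{sep} follows.

If $\vt_2\leq3\pi/4$, it suffices to show that $\int_{\vt_1}^{\vt_2}R^\flat\sin(\vt_2-\vt)d\vt\geq0$. This is clear for $\zeta_+$. Since $\Theta*\zeta$ is an average of small translates of $\Theta$, it remains to check that $\int_a^b\Theta\sin(b-\vt)d\vt\geq0$ for $a<b\leq\pi$. For $b\leq\pi/2$ the integrand is nonnegative. For $b\geq\pi/2$ it is nonpositive to the left of $b-\pi$ and nonnegative to the right, and its integral over $(-\infty,b]$ is $\frac\pi2\sin b\geq0$.

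If $\vt_1<0$ and $\vt_2>3\pi/4$, then
\[
\int_{\vt_1}^{\vt_2}\Theta\cos(\vt-\tfrac\pi4)\,d\vt\geq
\frac1{\sqrt2}\Big(\int_0^{\pi/2}\cos\vt\,d\vt-\int_{-\pi/2}^{-\pi/4}\cos\vt\,d\vt\Big)=\frac12 .
\]
Hence $\int_{\vt_1}^{\vt_2}R^\flat\cos(\vt-\frac\pi4)d\vt\geq\frac14$ if the support of $\zeta$ is small. An integration by parts gives $|\int_{\vt_1}^{\vt_2}qe^{i\vt}d\vt|\leq4\max q$. For small $\nu$ the left side of \eqref{sep} is therefore at least $1/8$, and $\br\vt^{-3/2}$ is integrable.
\end{proof}

\begin{lemma}\label{model}
If $\gamma$ is small, then \eqref{limit} has a smooth solution on $\R^2$ with the following properties. Here $V_0=V(\cdot,0)$, $I(y)=1+|\int_0^yB^2k^2dy'|$, and the constants do not depend on $y$.
\begin{itemize}
\item[(i)] $V\geq c\br\xi^{-1}$, $|\partial_\xi^jV|\leq C\br\xi^{-1-j}$ and $|\partial_\xi^jW|\leq CI\br\xi^{-3-j}$ for $j=0,1,2$.
\item[(ii)] $|\partial_\xi^j(V-V_0)|\leq C\br\xi^{-5-j}$ for $j=0,1$, and $-\sgn(\xi)V_0'\geq c\,\xi^{-2}$ for large $|\xi|$.
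\item[(iii)] For every $\Xi>0$ there is $c_\Xi>0$ such that
\[
\Big|\int_{\xi_1}^{\xi_2}\exp\Big(i\int_0^\xi\frac{d\xi'}{V(\xi',y)}\Big)d\xi\Big|\geq c_\Xi
\]
whenever $[\xi_1,\xi_2]$ meets $[-\Xi,\Xi]$ and $\int_{\xi_1}^{\xi_2}V^{-1}d\xi\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} The system \eqref{limit} is of Chaplygin gas type (compare \cite{CSW}), and the classical passage to a mass coordinate makes it linear. Suppose that $\tilde V>0$ and $\tilde W$ are functions of $(\vt,y)$ with
\begin{equation}\label{lin}
B^2\tilde V_y=\tilde W_\vt,\qquad \tilde W_y=B^2k^2\tilde V_\vt .
\end{equation}
Then $d\xi=\tilde Vd\vt+B^{-2}\tilde Wdy$ is a closed form, and $(\tilde V,\tilde W)$, as functions of $(\xi,y)$, solve \eqref{limit}. Eliminating $\tilde W$ and using $B_{yy}=k^2B$ gives
\begin{equation}\label{wave}
(B\tilde V)_{yy}=k^2(1+\partial_\vt^2)(B\tilde V).
\end{equation}

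{\bf Step 2.} For $\alpha\in\mathbb C$, let $P_\alpha(y)$ and $Q_\alpha(y)$ solve $X''=\alpha k^2X$ with Cauchy data $(1,0)$ and $(0,1)$ at $y=0$. They are entire in $\alpha$, and $P_1=B$. By \eqref{far}, the operator $\mathcal KX=\int_0^y(y-y')k^2X\,dy'$ satisfies
\[
0\leq c_0|y|-\mathcal K1\leq\gamma,\qquad 0\leq\mathcal K|y|\leq\gamma|y| .
\]
Summing the Neumann series, we obtain as $\gamma\to0$, uniformly in $y$ and for $\alpha$ in bounded sets,
\begin{equation}\label{PQ}
P_\alpha=1+\alpha c_0|y|+O(\gamma)(1+c_0|y|),\qquad Q_\alpha=y\,(1+O(\gamma)).
\end{equation}
Put $\lambda=c_0|y|/(1+c_0|y|)$, and let $\pm$ be the sign of $y$. Then
\begin{equation}\label{mult}
\frac{P_\alpha}B=1-\lambda+\lambda\alpha+(1-\alpha)\,O(\gamma),\qquad \frac{c_0Q_\alpha}B=\pm\lambda+O(\gamma).
\end{equation}
The factor $1-\alpha$ appears because the first error vanishes at $\alpha=1$. By Cauchy's estimates, the terms $O(\gamma)$ remain $O(\gamma)$ after differentiation in $\alpha$.

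Let $S\in C_c^\infty(\R)$ be real, even, and equal to one near zero. With $D=-i\partial_\vt$, define
\[
\tilde V=B^{-1}S(D/n)\big[P_{1-D^2}(y)R^0+c_0Q_{1-D^2}(y)(\zeta_+-\zeta_-)\big].
\]
This is a real solution of \eqref{wave}. For fixed $n$, the Fourier multipliers in it are convolutions with kernels that are bounded in the Schwartz class uniformly in $y$. Hence
\begin{equation}\label{symb}
|\partial_\vt^j\tilde V|\leq C_j\br\vt^{-1/2-j},\qquad j\geq0 .
\end{equation}
Let $R=(1-\lambda)R^0+\lambda R^\pm$. Since $|R'|\leq C\br\vt^{-3/2}$, we have $|S(D/n)R-R|\leq Cn^{-1}\br\vt^{-3/2}$. By \eqref{profiles} and \eqref{mult}, $|\tilde V-S(D/n)R|\leq C_n\gamma\br\vt^{-5/2}$. We fix $n$ large and then $\gamma$ small. Then $\tilde V\geq c\br\vt^{-1/2}$, and $\tilde V(\cdot,y)$ satisfies \eqref{sep} with a constant independent of $y$.

{\bf Step 3.} Set
\[
\tilde W=c_0\int_{-\infty}^\vt S(D/n)(\zeta_+-\zeta_-)\,d\vt'+\int_0^yB^2k^2\tilde V_\vt\,dy' .
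\]
Then \eqref{lin} holds. The first term is a Schwartz function, because $\zeta_+-\zeta_-$ has integral zero. Thus $|\partial_\vt^j\tilde W|\leq C_jI\br\vt^{-3/2-j}$.

By \eqref{PQ}, $B$ is comparable with $1+|y|$, so \eqref{far} and Fubini's theorem give $\int_\R IB^{-2}dy<\infty$. With $\xi(0,0)=0$, the function $\xi(0,y)$ is therefore bounded. Consequently $\vt\mapsto\xi$ is a diffeomorphism of $\R$, and $\br\xi$ is comparable with $\br\vt^{1/2}$ uniformly in $y$. Since $\partial_\xi=\tilde V^{-1}\partial_\vt$, we obtain (i), and (iii) follows from \eqref{sep}.

The first part of (ii) follows by integrating the second equation of \eqref{limit}, and its $\xi$-derivative, in $y$. The second part follows from
\[
\tilde V_\vt(\vt,0)=-\nu\sgn(\vt)|\vt|^{-3/2}+O(|\vt|^{-5/2}),\qquad|\vt|\to\infty.\qedhere
\]
\end{proof}

\begin{remark}
The vector joining the centers of the two spirals is $\int_\R B\tilde Ve^{i\vt}d\vt$. By \eqref{wave} it is an affine function of $y$. For the usual data $w+z=0$ it would be constant, while the spirals grow like $B$. The term $\zeta_+-\zeta_-$ is what makes the two axes skew.
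\end{remark}

\section{Global Solution of the Gauss-Codazzi System}\label{global}

The geodesic $\ell$ and the solution $(V,W)$ are now fixed. Below we introduce parameters $\eta$, $A$, $\omega$ and $\eps$. The letters $c,C$ denote positive constants, and $C_x$ denotes a locally bounded function of $x$. \emph{None of them depends on $t$ or on these parameters.} From now on, $X=O(Y)$ means $|X|\leq C_xY$.

Since (A3) bounds $\partial_\rho\ln k$ on one side only, we use $\rho$ as the time variable far out on each geodesic $x=\text{const}$. Choose a smooth function $Y(x)\geq1+10\rho(x,0)$. For $y\geq Y$ we have $|\rho-y|\leq Y/10$, and $\rho_y\geq4/5$ by the convexity of $\rho$. Let $\chi_0$ be a smooth even cutoff function with $0\leq\chi_0\leq1$ and $|\chi_0'|\leq2$, equal to one on $[-1,1]$ and to zero outside $[-2,2]$. Put
\[
t=\chi_0(y/Y)\,y+\big(1-\chi_0(y/Y)\big)\sgn(y)\rho .
\]
Then $t_y\geq3/5$, so $(x,t)$ are global coordinates. We have $t=y$ for $|y|\leq Y$, and $|t|=\rho$ for $|y|\geq2Y$. In this section $\dx$ is taken at fixed $t$. We write the estimates for $t\geq0$. The other half plane is treated by reflection.

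Let $J=y_t$ and $\kappa=Jk$. From \eqref{fermi},
\[
\Gamma^1_{22}=0,\qquad\Gamma^1_{12}=\dt\ln B,\qquad\Gamma^1_{11}=\dx\ln B+y_xB_y/B,\qquad\Gamma^2_{22}=\dt\ln J .
\]
Following \cite{CHW}, we introduce the weighted Riemann invariants
\[
r=\frac w\kappa=u+v,\qquad s=\frac z\kappa=u-v .
\]
With $\partial_\beta=\dt+\kappa s\dx$ and $\partial_\alpha=\dt+\kappa r\dx$, the system \eqref{wz} becomes
\begin{equation}\label{rs}
\partial_\beta r=F(r,s),\qquad\partial_\alpha s=F(s,r),
\end{equation}
where
\begin{gather*}
F(r,s)=-\sigma(r+s)+\kappa b_0r^2+\kappa b_1r(r+s)+\kappa^2b_2r^2s,\qquad\sigma=\tfrac12\dt\ln(B^2k),\\
b_0=\Gamma^1_{11}+\dx\ln(k\kappa),\qquad b_1=\Gamma^2_{12}-\Gamma^1_{11}-\dx\ln(\kappa\sqrt k),\qquad b_2=\Gamma^2_{11}.
\end{gather*}

Let $\tau=1+t$. Set $\Lambda=k_*(t)$ in case (S) and $\Lambda=\tau^{-1-\delta}$ in case (F), and put
\[
E=\tau\Lambda^2,\qquad\psi=\psi_0+E+\tau^{-1-\delta/2},\qquad\Psi(t)=\int_0^t\psi\,dt' .
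\]
In both cases $(\tau^{1+\delta}\Lambda)(t')\leq C(\tau^{1+\delta}\Lambda)(t)$ for $t'\leq t$, and $E$ is integrable. In particular $t^2\Lambda^2\leq C\int_t^{2t}E\,dt'\to0$. Since $\delta<1/2$, we obtain
\begin{equation}\label{Lam}
\begin{gathered}
k_*\leq C\Lambda,\qquad\tau\Lambda\to0,\qquad c\tau^{-2}\leq E\leq C\Lambda,\\
1+\int_0^t\tau^2\Lambda^2dt'\leq C\tau^2E,\qquad\Psi\leq C .
\end{gathered}
\end{equation}

\begin{lemma}\label{coef}
The functions $J$, $B/\tau$, $k/k_*(t)$ and their reciprocals are $O(1)$. So are $B_y$, $y_x$, $\tau\sigma_x$, the first two $x$-derivatives of $\ln J$, $\ln B$, $\ln k$, and the functions $b_0$, $b_1$, $b_2/\tau$ together with their first $x$-derivatives. Moreover,
\[
\dt\ln J=O(E),\qquad\dt\ln B=\tau^{-1}+O(E),\qquad\pm\dt\ln(k\tau^{1+\delta})\geq-C_x\psi,
\]
with the upper sign in case {\rm(S)} and the lower sign in case {\rm(F)}.
\end{lemma}

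\begin{proof}
Let $x$ range over a compact interval. It suffices to consider $t\geq t_0$, with $t_0$ so large that $t=\rho$ there.

Apply Gronwall's inequality to $G=\rho+\int_0^\rho(\rho-\rho')k^2G\,d\rho'$ and to its $\theta$-derivatives. By \eqref{kstar} and (A2), this gives $|\partial_\theta^jG|\leq C\rho$ for $j\leq2$. The identity $\rho G_\rho-G=\int_0^\rho\rho'k^2G\,d\rho'$ then gives
\[
\big|\partial_\theta^j(G_\rho/G-1/\rho)\big|\leq CE(\rho),\qquad j\leq2 .
\]
Let $\beta$ be the angle from $\partial_\rho$ to the geodesic $x=\text{const}$, and let $\mu=t\sin\beta$. The geodesic equations $\rho_y=\cos\beta$, $G\theta_y=\sin\beta$, $\beta_y=-G_\rho\theta_y$ become
\[
\mu_t=-\Big(\frac{G_\rho}G-\frac1t\Big)\mu,\qquad\theta_t=\frac{\mu}{G\sqrt{t^2-\mu^2}},\qquad J=\frac t{\sqrt{t^2-\mu^2}} .
\]
Thus $\mu$ is bounded. The right sides of the first two equations, and their derivatives of order at most two in $(\mu,\theta)$, are $O(E)$. Hence $\dx^j\mu$ and $\dx^j\theta$ are bounded for $j=1,2$. It follows that $\dx^j\theta_t$ and $\dx^j(J-1)$ are $O(t^{-2})$ for $j\leq2$, that $J_t=O(E)$, and that $y_x,y_{xx}$ are bounded. With (A2) and (A3) this proves the assertions on $J$ and $k$, and also $\dx\dt\ln k=O(1/t)$.

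Next, $\dt B=JB_y$ and $\dt B_y=Jk^2B$. Since $tk_*^2$ is integrable, Gronwall's inequality for this system and its $x$-derivatives gives $\dx^jB=O(t)$ and $\dx^jB_y=O(1)$ for $j\leq2$. Also $t=O(B)$, because $B_y$ is positive and increasing. From
\[
\dt(tB_y-B)=(1-J)B_y+tJk^2B=O(\tau^2\Lambda^2)
\]
we get $\dt\ln B=JB_y/B=1/t+O(E)$. The preceding bounds also give $\dx\dt\ln B=O(1/t)$.

Finally, the Hessian of $\rho$ is $GG_\rho\,d\theta^2$, so $\Gamma^2_{12}=-GG_\rho\theta_x\theta_t$ and $\Gamma^2_{11}=-GG_\rho\theta_x^2$. The bounds for $b_0,b_1,b_2$ follow.
\end{proof}

We now choose the radius of the scrolls. Let $A(x)\geq1$ be smooth, even, and increasing in $|x|$. ``$A$ is large'' will mean that $A$ exceeds finitely many given locally bounded functions. Choose $x_0>0$ with $2x_0A(x_0)\leq1$. For $x\geq x_0$ put
\[
\omega(x)=\int_0^\infty x'\exp\Big(-\int_0^{x+x'}A\Big)dx' .
\]
Extend $\omega$ to a smooth even function that is nonincreasing in $|x|$ and equal to one near zero. Then $|\omega'|\geq A\omega$ for $|x|\geq x_0$. Moreover $\omega''$ is bounded, and hence so is $\omega'^2/\omega$, because $\omega>0$. Define
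\[
h_1=\eps V_0(x/\eps),\qquad h=h_1\omega,\qquad m=h_1\Big(\frac{\omega^2}{x^2+\eps^2}+\omega'^2\Big)^{1/2}.
\]
Here $h$ is the initial radius, and $m$ measures its relative change over one turn.

By Lemma \ref{model}, $h_1$ is comparable with $\eps^2(x^2+\eps^2)^{-1/2}$, and $|h_1^{(j)}|\leq Ch_1(x^2+\eps^2)^{-j/2}$ for $j=1,2$. If $\eps$ is small, depending on $\omega$, it follows that
\begin{equation}\label{hm}
\begin{gathered}
Ah\leq m\leq C,\qquad|h'|\leq Cm,\qquad h|h''|+h|m'|\leq Cm^2+h\leq Cm,\\
m^2\leq h\quad\text{for }|x|\geq\sqrt\eps .
\end{gathered}
\end{equation}
For $|x|\leq2\sqrt\eps$ we have $\omega=1$. There $h$ and $m$ are comparable with $\eps\br{x/\eps}^{-1}$ and $\br{x/\eps}^{-2}$, and $|x|m\leq h$. The first inequality in \eqref{hm} will be used repeatedly: \emph{for large $A$, a given quantity $O(h)$ is an arbitrarily small multiple of $m$, uniformly in $x$.}

Put $a_1=J/B^2$, $a_2=JB^2k^2$ and $a_i^0=a_i(0,t)$. The functions
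\[
v^\eps=\eps V\big(x/\eps,y(0,t)\big),\qquad\Pi^\eps=\eps W\big(x/\eps,y(0,t)\big)
\]
satisfy
\begin{equation}\label{frozen}
\Pi^\eps_t+a_1^0\Pi^\eps\Pi^\eps_x=a_2^0v^\eps v^\eps_x,\qquad v^\eps_t+a_1^0(\Pi^\eps v^\eps_x-v^\eps\Pi^\eps_x)=0 .
\end{equation}
With $\chi=\chi_0(x/\sqrt\eps)$, define an approximate solution $\bar r=\bar u+\bar v$, $\bar s=\bar u-\bar v$ by
\begin{equation}\label{approx}
\begin{split}
\bar v&=\chi v^\eps+(1-\chi)h,\\
B^2k\,\bar u=\bar\Pi&=\chi\Pi^\eps+\int_0^t\big[a_2(\bar v\bar v_x+b_0\bar v^2)-\chi a_2^0v^\eps v^\eps_x\big]dt' .
\end{split}
\end{equation}
Note that $I\leq C\tau^2E$ by \eqref{Lam}. So Lemma \ref{model} gives $|\Pi^\eps|\leq C\tau^2Ehm$ and $|\Pi^\eps_x|\leq C\tau^2Em^2$ on the support of $\chi$, and everywhere
\begin{equation}\label{vbar}
ch\leq\bar v\leq Ch,\qquad|\bar v_x|\leq Cm,\qquad h|\bar v_{xx}|\leq C(m^2+h),\qquad|\bar v_t|\leq CEhm^2 .
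\end{equation}
By part (ii) of that lemma, $|\bar v_x-h'|\leq Cm^3$ on the support of $\chi$, and $-\sgn(x)h'\geq cm$ for large $|x|/\eps$. Hence there is a constant $\Xi_1$ such that
\begin{equation}\label{mono}
-\sgn(x)\,\bar v_x\geq cm\qquad\text{for }|x|\geq\eps\Xi_1 .
\end{equation}

\begin{theorem}\label{exist}
Let $\eta>0$ be small. If $A$ is large, depending on $\eta$, and $\eps$ is small, then \eqref{rs} has a smooth solution on $\R^2$ which equals $(\bar r,\bar s)$ at $t=0$ and satisfies
\begin{equation}\label{goal}
|v-\bar v|\leq\eta hm,\qquad w,z=O(\Lambda h).
\end{equation}
In particular $v\geq ch$, so that $w>z$.
\end{theorem}

For an arbitrary pair $(r,s)$, let
\[
\cE_1=r_t+\kappa sr_x-F(r,s),\qquad\cE_2=s_t+\kappa rs_x-F(s,r),\qquad\cE_\pm=\tfrac12(\cE_1\pm\cE_2).
\]
Explicitly,
\begin{equation}\label{Epm}
\begin{split}
\cE_+&=u_t+2\sigma u-\kappa(vv_x+b_0v^2)+\kappa uu_x-\kappa(b_0+2b_1)u^2-\kappa^2b_2u(u^2-v^2),\\
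\cE_-&=v_t+\kappa(uv_x-vu_x)-2\kappa(b_0+b_1)uv-\kappa^2b_2v(u^2-v^2).
\end{split}
\end{equation}
Every quadratic term of $\cE_-$ contains $u$ or $u_x$. Through these factors, the coefficient $\kappa$, which need not be integrable, will be replaced by the integrable function $E$.

\begin{lemma}\label{resid}
We have $\kappa\bar u=O(Ehm)$, $\kappa\bar u_x=O(Em)$ and $\kappa\,\cE_\pm(\bar r,\bar s)=O(\Lambda Eh^2)$.
\end{lemma}

\begin{proof}
By Lemma \ref{coef}, $a_1$ and $\dx a_1$ are $O(\tau^{-2})$, while $a_2$ and $\dx a_2$ are $O(\tau^2\Lambda^2)$. Thus \eqref{Lam} and \eqref{vbar} give
\[
\bar\Pi=O(\tau^2Ehm),\qquad\bar\Pi_x=O\big(\tau^2E(m^2+h)\big).
\]
The first two assertions follow, since $\kappa\bar u=a_1\bar\Pi$. Next, $\bar\Pi_t=B^2k(\bar u_t+2\sigma\bar u)$. So \eqref{frozen}, \eqref{approx} and \eqref{Epm} yield
\begin{equation}\label{res2}
\begin{split}
\kappa\cE_+&=a_1\big(a_1\bar\Pi\bar\Pi_x-\chi a_1^0\Pi^\eps\Pi^\eps_x\big)+O(E^2h^2),\\
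\cE_-&=\bar v_t+a_1(\bar\Pi\bar v_x-\bar v\bar\Pi_x)+O(Eh^2).
\end{split}
\end{equation}
If $|x|\geq\sqrt\eps$, then $m^2\leq h$. Each term of the first line is then $O(E^2h^2)$, and each term of the second is $O(Eh^2)$.

If $|x|\leq\sqrt\eps$, then $\bar v=v^\eps$, $a_i-a_i^0=O(|x|a_i)$ and $|x|m\leq h$. Hence
\[
\bar\Pi-\Pi^\eps=\int_0^t\big[(a_2-a_2^0)v^\eps v^\eps_x+a_2b_0(v^\eps)^2\big]dt'=O(\tau^2Eh^2),
\]
and the $x$-derivative of this difference is $O(\tau^2Eh)$. Replacing $\bar\Pi,a_1$ by $\Pi^\eps,a_1^0$ therefore changes the two lines of \eqref{res2} by $O(E^2h^2)$ and $O(Eh^2)$. After this replacement the explicit terms cancel, by \eqref{frozen}. Since $E$ and $\kappa$ are $O(\Lambda)$, the lemma follows.
\end{proof}

As in \cite{H,CHW}, we also use the quantities $\tilde r=(r-s)r_x$ and $\tilde s=(r-s)s_x$. For a solution of \eqref{rs}, differentiation gives
\begin{equation}\label{tilde}
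\begin{split}
\partial_\beta(r-s)&=\mathcal Q\,(r-s)+\kappa\tilde s,\qquad\mathcal Q=\kappa(b_0+b_1)(r+s)+\kappa^2b_2rs,\\
\partial_\beta\tilde r&=(\mathcal Q-\kappa_xs+F_r)\tilde r+F_s\tilde s+(r-s)F_x ,
\end{split}
\end{equation}
and a symmetric equation for $\partial_\alpha\tilde s$. Here $F_x$ is the derivative of $F(r,s)$ at fixed $r,s$. The equations for $\tilde r,\tilde s$ are linear.

In the next two lemmas, $(r,s)$ is a smooth solution with the data of Theorem \ref{exist} on a trapezoid $\Delta=\{0\leq t\leq t_1,\ |x|\leq n-t\}$, and satisfies the \emph{a priori} assumptions
\begin{equation}\label{apriori}
|w|,|z|\leq\tfrac12,\qquad|v-\bar v|\leq\tfrac12\bar v .
\end{equation}
Thus backward characteristics stay in $\Delta$ until $t=0$. The basic control function is
\[
\phi=h^2\exp\big(H(x)\Psi(t)\big),\qquad\phi_t=H\psi\phi,
\]
where the smooth function $H\geq1$ will be chosen before $A$. Whatever $H$ is, \eqref{hm} shows that for large $A$
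\begin{equation}\label{phi}
\phi\leq\eta hm\leq h,\qquad h|\phi_x|+h^2|\phi_{xx}|\leq C\phi,\qquad h|H'|\leq C,
\end{equation}
with $C$ independent of $H$.

\begin{lemma}\label{slow}
In case {\rm(S)}, the estimates \eqref{goal} hold in $\Delta$ if $A$ is large, independently of $\Delta$.
\end{lemma}

\begin{proof}
Here $\kappa$ and $\Lambda$ are comparable, locally uniformly in $x$. All bounds in this proof are independent of $H$.

{\bf Step 1.} For $\iota=\pm1$ define $r^\iota=u^\iota+v^\iota$ and $s^\iota=u^\iota-v^\iota$ by
\[
v^\iota=\bar v+\iota\phi,\qquad
u^\iota=\bar u+\frac1{B^2k}\int_0^ta_2\big[v^\iota v^\iota_x+b_0(v^\iota)^2-\bar v\bar v_x-b_0\bar v^2\big]dt' .
\]
By \eqref{vbar} and \eqref{phi}, the bracket is $O(\phi)$ and its $x$-derivative is $O(\phi/h)$. Since $\phi$ increases with $t$, \eqref{Lam} and Lemma \ref{resid} give
\[
u^\iota-\bar u=O(\tau\Lambda\phi),\quad(u^\iota-\bar u)_x=O(\tau\Lambda\phi/h),\quad\bar u=O(\tau\Lambda h),\quad\bar u_x=O(\tau\Lambda).
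\]
In particular $r^\iota,s^\iota=O(h)$ and $r^\iota_x,s^\iota_x=O(1)$.

By construction, $u_t+2\sigma u-\kappa(vv_x+b_0v^2)$ has the same value for $(u^\iota,v^\iota)$ as for $(\bar u,\bar v)$. Every other term in \eqref{Epm}, except $v_t$, changes by $O(\kappa\tau\Lambda\phi)=O(E\phi)$. Also $\cE_\pm(\bar r,\bar s)=O(E\phi)$ by Lemma \ref{resid}. Therefore
\begin{equation}\label{super}
\iota\,\cE_1(r^\iota,s^\iota)\geq(H-C_x)\psi\phi,\qquad-\iota\,\cE_2(r^\iota,s^\iota)\geq(H-C_x)\psi\phi .
\end{equation}

{\bf Step 2.} We claim that in $\Delta$
\begin{equation}\label{trap}
\iota(r^\iota-r)>0,\qquad\iota(s-s^\iota)>0\qquad(\iota=\pm1).
\end{equation}
This holds at $t=0$. Consider a point at the first time when one of the inequalities becomes an equality. There $r-r^\iota$ and $s-s^\iota$ are $O(\phi)$ for both values of $\iota$.

If $r=r^\iota$ at this point, then $\iota\partial_\beta(r^\iota-r)\leq0$. On the other hand,
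\[
\partial_\beta(r^\iota-r)=\cE_1(r^\iota,s^\iota)+(s-s^\iota)\big(\sigma+\kappa r^\iota_x-\kappa b_1r-\kappa^2b_2r^2\big).
\]
By Lemma \ref{coef}, the last factor is at least
\[
\frac{1-\delta}{2\tau}-C_x\psi-C_x\Lambda .
\]
This is at least $-C_x\psi$ with a larger $C_x$, because $\tau\Lambda\to0$ and $\psi$ has a positive lower bound on bounded intervals. Since $0\leq\iota(s-s^\iota)\leq C_x\phi$, we get from \eqref{super}
\[
\iota\partial_\beta(r^\iota-r)\geq(H-C_x)\psi\phi .
\]
Choosing $H>C_x$ gives a contradiction. If $s=s^\iota$, the same argument applies to
\[
\partial_\alpha(s-s^\iota)=-\cE_2(r^\iota,s^\iota)+(r^\iota-r)\big(\sigma+\kappa s^\iota_x-\kappa b_1s-\kappa^2b_2s^2\big).
\]
This proves \eqref{trap}. It follows that $r,s=O(h)$ and $|v-\bar v|<\phi\leq\eta hm$.
\end{proof}

\begin{lemma}\label{fast}
In case {\rm(F)}, the estimates \eqref{goal} hold in $\Delta$ if $A$ is large, independently of $\Delta$.
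\end{lemma}

\begin{proof}
Now $\Lambda\leq\psi$. By Lemma \ref{coef}, both $\dt\ln(\Lambda/\kappa)$ and $\dt\ln(\Lambda/\kappa)+2\sigma=\dt\ln(\Lambda B^2/J)$ are at least $-C_x\psi$. That is,
\begin{equation}\label{rate}
\dt\ln(\Lambda/\kappa)\geq|\sigma|-\sigma-C_x\psi .
\end{equation}

{\bf Step 1.} Let $P=r-\bar r$, $Q=s-\bar s$ and $\Phi=\Lambda\phi/\kappa$. We claim that $|P|,|Q|<\Phi$. As long as $|P|,|Q|\leq\Phi$, we have $\kappa r,\kappa s=O(\Lambda h)$. Lemma \ref{resid} then gives
\[
\partial_\beta P=F(r,s)-F(\bar r,\bar s)-\kappa\bar r_xQ-\cE_1(\bar r,\bar s)=-\sigma(P+Q)+O(\psi\Phi).
\]
At a first point where $|P|=\Phi$, we would have $\partial_\beta\Phi\leq\partial_\beta|P|\leq(|\sigma|-\sigma+C_x\psi)\Phi$. But \eqref{phi} and \eqref{rate} give
\[
\partial_\beta\Phi\geq\big(|\sigma|-\sigma+(H-C_x)\psi\big)\Phi .
\]
The functions $C_x$ do not depend on $H$, so this is impossible for large $H$. The same argument applies to $Q$. Thus
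\begin{equation}\label{step1}
w,z=O(\Lambda h),\qquad|v-\bar v|\leq\Lambda\phi/\kappa .
\end{equation}

{\bf Step 2.} The last bound deteriorates as $t\to\infty$, so we also estimate derivatives. By Lemma \ref{coef} and \eqref{step1}, $\kappa F_x=O(\Lambda h/\tau)$. By \eqref{apriori}, $r-s=O(h)$. So \eqref{tilde} reads
\[
\partial_\beta\tilde r=-\sigma(\tilde r+\tilde s)+O(\psi)\big(|\tilde r|+|\tilde s|+\Phi_1\big),\qquad
\Phi_1=\frac\Lambda\kappa\,\tau^{\delta/2}hm\,He^{H\Psi},
\]
and likewise for $\partial_\alpha\tilde s$, with bounds independent of $H$. At $t=0$ we have $\tilde r,\tilde s=O(hm)$. For large $H$, the argument of Step 1 with $\Phi_1$ in place of $\Phi$ gives $|\tilde r|,|\tilde s|<\Phi_1$.

We now fix $H$ and allow $C_x$ to depend on it. The first line of \eqref{tilde} and \eqref{vbar} give
\begin{equation}\label{tail}
\partial_\beta(v-\bar v)=O(\tau^{-1-\delta/2}hm).
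\end{equation}

{\bf Step 3.} For large $A$ we have $|z|\leq\delta\Lambda$. So the backward characteristic of $\partial_\beta$ through $(x,t)$ stays over $[x-1,x+1]$. Along it, $\partial_\beta\ln h$ and $\partial_\beta\ln m$ are $O(\Lambda)$, so $h$ and $m$ change at most by a factor $C_x$. Given $T\geq1$, use \eqref{step1} up to time $T$ and \eqref{tail} afterwards. This gives
\[
|v-\bar v|(x,t)\leq C_{x,T}\,h^2(x)+C_xT^{-\delta/2}h(x)m(x),
\]
where $C_{x,T}$ is locally bounded in $(x,T)$ and independent of $A,\omega,\eps$. Choose a locally bounded $T=T(x)$ with $C_xT^{-\delta/2}\leq\eta/2$, and then $A\geq2C_{x,T(x)}/\eta$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
We use the classical local theory of quasilinear hyperbolic systems in one space variable \cite{LY}. Smooth data have a unique local smooth solution, and on a compact domain of determinacy it continues as long as its $C^1$ norm stays bounded.

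For small $\eta$ and large $A$, the estimates \eqref{goal} imply \eqref{apriori} with $\frac14$ in place of $\frac12$, and they hold at $t=0$. By Lemmas \ref{slow} and \ref{fast}, they persist as long as the solution exists in the triangle $\{t\geq0,\ |x|\leq n-t\}$. There $r,s$ are bounded and $r-s$ has a positive lower bound. The linear system \eqref{tilde} bounds $\tilde r,\tilde s$, and hence all first derivatives of $r,s$. So the solution exists in the whole triangle. Letting $n\to\infty$ and arguing in the same way for $t\leq0$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{embed}

Let $\f$ be the isometric immersion given by Theorem \ref{exist}, and let $\mathbf n$ be its unit normal. We shall choose a constant $\Xi_2>\Xi_1$, then $\eta$, then $A$, and finally $\eps$.

We return to the coordinates $(x,y)$ of \eqref{fermi}, and from now on differentiate $\f$ in them. Since $\sqrt{|\mathfrak g|}=BJ$ in the coordinates $(x,t)$, formula \eqref{II} reads
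\[
\II=\frac Bv(dx-w\,dt)(dx-z\,dt),\qquad dt=\frac{dy-y_x\,dx}J .
\]
By Lemma \ref{coef} and \eqref{goal}, its coefficients in the coordinates $(x,y)$ satisfy
\begin{equation}\label{IIxy}
\II_{xx}=\frac Bv\big(1+O(h)\big),\qquad\II_{yy}=O(Eh).
\end{equation}
On $y=0$ we have $\II_{xy}=-\kappa\bar u/\bar v$. This vanishes for $|x|\geq2\sqrt\eps$ and is bounded by $C\br{x/\eps}^{-2}$ elsewhere.

Since $\f_{xy}=\II_{xy}\mathbf n$ on $y=0$, the vector $\f_y(x,0)$ equals a constant unit vector $\e_\pm$ for $\pm x\geq2\sqrt\eps$, and $|\f_y(x,0)-\e_\pm|\leq Ch$ for $\pm x\geq0$. Since $\f_{yy}=\II_{yy}\mathbf n$ and $E$ is integrable, we conclude that for all $y$
\begin{equation}\label{axis}
\f_y=\e_\pm+O(h)\quad\text{for }\pm x\geq0,\qquad|\e_+-\e_-|\leq C\eps .
\end{equation}
In particular we may assume that $|\e_+-\e_-|\leq1/10$ and that $|\f_y-\e_+|\leq1/10$ everywhere. Thus the geodesics $x=\text{const}$ are mapped to curves nearly parallel to $\e_+$. It remains to study the curves $y=\text{const}$.

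\begin{lemma}\label{chord}
The parameters can be chosen so that every chord $\mathbf c=\f(x',y)-\f(x,y)$ satisfies $|\mathbf c\cdot\e_+|\leq\frac12|\mathbf c|$, and so that for all $x,y$ and $d>0$
\begin{equation}\label{lower}
\inf_{|x'-x|\geq d}|\f(x',y)-\f(x,y)|>0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$. The choices below do not depend on it. The unit tangent $\mathbf T=\f_x/B$ satisfies
\begin{equation}\label{T}
\mathbf T_x=B^{-1}\II_{xx}\,\mathbf n-B_y\,\f_y .
\end{equation}

{\bf Step 1.} We first describe one scroll. Let $x\geq0$; the case $x\leq0$ is the same with $\e_-$. By \eqref{axis}, the plane $\e_+^\perp$ can be identified with $\mathbb C$ in such a way that the argument $\vt$ of the projection of $\mathbf T$ satisfies
\begin{equation}\label{angle}
\mathbf T=e^{i\vt}+O(h),\qquad\mathbf n=ie^{i\vt}+O(h),\qquad\vt_x=v^{-1}\big(1+O(h)\big).
\end{equation}
The last relation follows from \eqref{IIxy} and \eqref{T}. Take $A$ so large that all terms $O(h)$ in this proof are at most $\eta m$. With $\varrho=B\bar v$, we obtain from \eqref{goal}
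\begin{equation}\label{df}
\frac{d\f}{d\vt}=\varrho\,(e^{i\vt}+\mathbf a),\qquad\mathbf a\in\R^3,\quad|\mathbf a|\leq C\eta m .
\end{equation}
The $x$-derivatives at fixed $y$ and at fixed $t$ differ by $(y_x/J)\dt$. Hence along our curve
\[
\bar v\,\frac{d\ln\varrho}{dx}=\bar v_x+O(h),
\]
where $\bar v_x$ is the derivative in \eqref{mono}. For $x\geq\eps\Xi_1$ and small $\eta$, \eqref{mono} and \eqref{hm} therefore give
\begin{equation}\label{spiral}
-\frac{d\varrho}{d\vt}\geq cm\varrho,\qquad\Big|\frac d{d\vt}\ln(m\varrho)\Big|\leq C .
\end{equation}

Let $\eps\Xi_1\leq x_1<x_2$, with angles $\vt_1<\vt_2$ and chord $\mathbf c$. Put
\[
Z=\int_{\vt_1}^{\vt_2}\varrho e^{i\vt}d\vt\in\e_+^\perp,\qquad M=\int_{\vt_1}^{\vt_2}m\varrho\,d\vt .
\]
By \eqref{df}, $|\mathbf c-Z|\leq C\eta M$. By \eqref{spiral}, $M\leq C\varrho(x_1)$, and an integration by parts gives $|Z|\leq2\varrho(x_1)$. Thus
\begin{equation}\label{small}
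|\mathbf c|\leq C\varrho(x_1).
\end{equation}
If moreover $\vt_2-\vt_1\geq1$, then \eqref{TK} with $q=\varrho$ and \eqref{spiral} give
\[
|Z|\geq c\int_{\vt_1}^{\vt_2}m\varrho\,\big(1-\cos(\vt-\vt_1)\big)d\vt\geq cM,
\]
because $m\varrho$ changes by a bounded factor on unit intervals. For small $\eta$ we obtain in this case
\begin{equation}\label{nested}
|\mathbf c-Z|\leq\tfrac1{10}|Z|,\qquad|\mathbf c|\geq c\int_{x_1}^{x_2}mB\,dx .
\end{equation}

{\bf Step 2.} Now let $x_1<x_2$ be arbitrary, with chord $\mathbf c$, and put $\Omega=\int_{x_1}^{x_2}\bar v^{-1}dx$. There are three cases.

\emph{Case 1: $\Omega\leq3/2$.} By \eqref{T}, $|\mathbf T_x|\leq(1+C\eta)/\bar v$. So $\mathbf T$ stays within an angle $\pi/3$ of one of its values, and $|\mathbf c|\geq\frac12\int_{x_1}^{x_2}B\,dx$. Since $|\mathbf T\cdot\e_+|\leq|\f_y-\e_+|\leq1/10$, we get $|\mathbf c\cdot\e_+|\leq|\mathbf c|/5$.

\emph{Case 2: $\Omega>3/2$ and $[x_1,x_2]$ does not meet $[-\eps\Xi_1,\eps\Xi_1]$.} Then $\vt_2-\vt_1\geq1$, and \eqref{nested} holds with $Z$ orthogonal to $\e_+$ or to $\e_-$. Hence $|\mathbf c\cdot\e_+|\leq|Z|/5\leq|\mathbf c|/2$.

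\emph{Case 3: $\Omega>3/2$ and $[x_1,x_2]$ meets $[-\eps\Xi_1,\eps\Xi_1]$.} Let $B_0=B(0,y)$ and
\[
[\eps\xi_1,\eps\xi_2]=[x_1,x_2]\cap[-\eps\Xi_2,\eps\Xi_2].
\]
On this interval, as $\eps\to0$ and uniformly in $y$, we have $B/B_0\to1$ and $\bar v/(\eps V(x/\eps,y))\to1$. By \eqref{axis}, the relations \eqref{angle} hold on the whole interval with the axis $\e_+$ and with errors at most $C\eps$.

If $\Xi_2$ is large and $\eps$ is small, then $\int_{\xi_1}^{\xi_2}V^{-1}d\xi\geq1$. Indeed, either nothing was cut off from $[x_1,x_2]$, or $[\xi_1,\xi_2]$ contains one of the intervals $\pm[\Xi_1,\Xi_2]$. By Lemma \ref{model}(iii) and \eqref{goal}, the chord over $[\eps\xi_1,\eps\xi_2]$ lies within $C(\Xi_2)(\eta+\eps)\eps B_0$ of a vector $Z\in\e_+^\perp$ with $|Z|\geq c_{\Xi_1}\eps B_0$. By \eqref{small}, the parts cut off contribute at most $C\eps B_0/\Xi_2$. We take $\Xi_2$ large, and then $\eta$ and $\eps$ small. Then $|\mathbf c-Z|\leq|Z|/10$, and hence $|\mathbf c\cdot\e_+|\leq|\mathbf c|/2$.

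In all three cases
\[
|\mathbf c|\geq c\min\Big\{\eps B_0,\ \int_{x_1}^{x_2}mB\,dx\Big\},
\]
which gives \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take two points $(x,y)$ and $(x',y')$, and let $\mathbf c=\f(x',y)-\f(x,y)$. Since $|\f_y-\e_+|\leq1/10$,
\[
\big|\f(x',y')-\f(x,y)-\mathbf c-(y'-y)\e_+\big|\leq\tfrac1{10}|y'-y| .
\]
Lemma \ref{chord} gives $|\mathbf c+(y'-y)\e_+|\geq\frac12(|\mathbf c|+|y'-y|)$. Therefore
\[
|\f(x',y')-\f(x,y)|\geq\tfrac25\big(|\f(x',y)-\f(x,y)|+|y'-y|\big).
\]
By \eqref{lower}, the convergence $\f(x',y')\to\f(x,y)$ forces $y'\to y$ and $x'\to x$. So the smooth isometric immersion $\f$ is injective, and its inverse is continuous on its image. It is an embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose the set lies in the geodesic disc $\{\rho<\rho_0\}$. Choose a smooth positive function $\hat k$ equal to $k$ for $\rho\leq\rho_0$ and to $\rho^{-2}$ for $\rho\geq\rho_0+1$. Solve $\hat G_{\rho\rho}=\hat k^2\hat G$ with $\hat G(\theta,0)=0$ and $\hat G_\rho(\theta,0)=1$. The metric $\hat G^2d\theta^2+d\rho^2$ on the plane is smooth and complete, has curvature $-\hat k^2$, and agrees with the given metric on the disc. Since $\hat G\leq C\rho$, it satisfies (A1), (A2) and (F). Theorem \ref{main} applies.
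\end{proof}

\end{document}
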